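\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbT}{\mathbb T}
\newcommand{\kk}{\mathbf k}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tm}{\trianglelefteq}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Fn}{Fn}
\DeclareMathOperator{\st}{st}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
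\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Kaplansky's problem can depend on the space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is relatively consistent with ZFC that $c_0$ and $C[0,1]$ have discontinuous homomorphisms into Banach algebras, while every homomorphism from $\ell_\infty$ into a Banach algebra is continuous. In the same model all homomorphisms from von Neumann algebras into Banach algebras are continuous.

The proof combines a finite support iteration with a regularity theorem for families of non-archimedean seminorms indexed by open subsets of the plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{homomorphism} between complex algebras is a linear and multiplicative map. For a C*-algebra $A$ let $D(A)$ be the assertion that some homomorphism from $A$ into a Banach algebra is discontinuous. Kaplansky's problem, which originates in \cite{Kap:Normed}, asks whether $D(C(X))$ holds for an infinite compact Hausdorff space $X$.

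Dales and Esterle proved that the Continuum Hypothesis, CH, implies $D(C(X))$ for every such $X$ (\cite{Da:Disc}, \cite{Es}). Solovay and Woodin showed that it is consistent that $D(C(X))$ fails for every $X$ (see \cite{DW:Ind}). Woodin later obtained the conclusion of Dales and Esterle in the Cohen model, where $2^{\aleph_0}=\aleph_2$ (\cite{Wo}). This was taken further by Dumas, who has $2^{\aleph_0}=\aleph_3$ (\cite{Du}), and by Aoki, who adds a fragment of Martin's Axiom (\cite{Ao}).

In each of these models the answer is the same for all infinite $X$. The question of how far the answer for one space determines the answer for another was taken up by Johnson in 1976 (\cite{Jo}). For every infinite $X$, ZFC proves
\begin{equation}\label{E.imp}
D(\ell_\infty)\ \Longrightarrow\ D(C(X))\ \Longrightarrow\ D(c_0)
\end{equation}
(see \cite{DW:Ind}). Hence Kaplansky's problem is a single problem exactly if $D(c_0)$ implies $D(\ell_\infty)$. To the best of our knowledge it has remained open whether this implication is a theorem of ZFC. We show that it is not.

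\begin{theorem}\label{T}
There is a ccc forcing extension of $L$ in which $2^{\aleph_0}=\aleph_2$ and both of the following hold.
\begin{enumerate}
\item There is a discontinuous homomorphism from $c_0$ into a Banach algebra.
\item Every homomorphism from $\ell_\infty$, or from any other von Neumann algebra, into a Banach algebra is continuous.
\end{enumerate}
\end{theorem}

\begin{corollary}
It is relatively consistent with ZFC that $D(C(X))$ holds for every infinite compact metrizable $X$, while $D(A)$ fails when $A$ is $C(\beta\omega)$, $C(\beta\omega\setminus\omega)$, $L^\infty[0,1]$ or any other quotient of a von Neumann algebra. Therefore ZFC does not decide whether the answer to Kaplansky's problem depends on the space.
\end{corollary}

\begin{proof}
By the open mapping theorem, $D$ passes from a quotient of $A$ to $A$. If $X$ is infinite and metrizable then the unitization of $c_0$ is a quotient of $C(X)$. Now apply Theorem~\ref{T}, and compare with the situation under CH.
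\end{proof}

\subsection{The plan}
A discontinuous homomorphism from $\ell_\infty$ gives a seminorm on all the infinitesimals of some ultrapower of $\R$. In \S\ref{S.local} we show that if an $\omega_1$-sequence has a limit in such an ultrapower, then a single real witnesses this in terms of the seminorm. For $c_0$ it suffices to norm the maximal ideal of a coarser valuation ring, that of an ultraproduct $\prod_\cV\R_{\cW_k}$ of ultrapowers. In \S\ref{S.tame} we show that this can be done if the ultraproduct is the union of a chain of what we call tame extensions.

In \S\ref{S.iteration} we construct $\cV$ and the $\cW_k$ along an iteration of length $\omega_2$, keeping the extensions tame, and we use $\diamondsuit$ to destroy all seminorms of the first kind. If such a seminorm lives on an ultrafilter unrelated to $\cV$, we add a limit that has no witness by a forcing which acts away from $\cV$. The main difficulty is $\cV$ itself, whose ultrapower is part of the field that we want to norm. Here the new limit is a limit of numbers $a_\alpha+b_\alpha x$, with $x$ a Cohen real. The result of \S\ref{S.strips} shows that for suitably generic lines $(a_\alpha,b_\alpha)$ this does not spoil tameness for the coarser valuation. The underlying reason is that the space of real lines is connected and a valued field is not.

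\subsection{Notation and conventions}
Ultrafilters are nonprincipal ultrafilters on $\omega$ unless stated otherwise, and $\R_\cY=\R^\omega/\cY$. We identify sequences with their classes, and write $u\ll t$ if $u/t$ is infinitesimal. The valuation ring of any valued field is denoted by $\cO$ and its maximal ideal by $\fm$. In $\R_\cY$ the ring $\cO$ consists of the finite elements. Ultraproducts are $\aleph_1$-saturated, and `saturation' refers to this fact.

Two filters are \emph{nearly coherent} if their images under some finite-to-one map have a common extension. We use the following standard facts (see \cite{Bl}). On ultrafilters this is an equivalence relation, and nonisomorphic selective ultrafilters are inequivalent. If $\cF$ and $\cY$ are not nearly coherent, $g,h\in\omega^\omega$ and $h\to\infty$, then
\begin{equation}\label{E.nc}
\{n: [h(n),g(n)]\cap S=\emptyset\}\in\cF\quad\text{for some }S\in\cY.
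\end{equation}

\section{Local norms}\label{S.local}

A \emph{local norm} at $\cY$ is a submultiplicative seminorm $\|\cdot\|$ on the infinitesimals of $\R_\cY$ such that $\|a^k\|^{1/k}\to0$ for all $a$, together with a sequence $\tau$ of positive reals that tends to $0$ and satisfies $\|\tau^k\|>0$ for all $k$.

\begin{lemma}\label{L.local}
If $D(A)$ holds for a von Neumann algebra $A$, then there is a local norm at some ultrafilter. If there is one at $\cY$, then there is one at every nonprincipal image $f(\cY)$.
\end{lemma}

\begin{proof}
A homomorphism from a C*-algebra into a Banach algebra is continuous if it is continuous on every C*-subalgebra generated by one self-adjoint element (\cite{Si}, \cite{Cu}). So we may assume $A=C(X)$. By the Bade--Curtis theorem (\cite{BC}), for some $p\in X$ there is a nonzero homomorphism $\theta$ from $M_p=\{a:a(p)=0\}$ into a commutative radical Banach algebra which annihilates all functions vanishing near $p$.

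Fix $a\in M_p$ with $0\le a\le1$ and $\theta(a)\ne0$. Let $e_j$ be its spectral projection for $(2^{-j-1},2^{-j}]$, and let $\phi(u)=\sum_ju(j)e_j$ for $u\in\ell_\infty$. Then $e_j(p)=0$ for all $j$, and $\phi(1)(p)=1$ since $a$ does not vanish near $p$. Thus $\phi(u)(p)=\lim_\cY u$ for some $\cY$. Let $\|u\|=\|\theta(\phi(u))\|$ and $\tau(j)=1/(j+1)$. Since $a\in\phi(\tau)^kM_p$ for all $k$, this is a local norm.

For the second assertion use $u\mapsto\|u\circ f\|$ and the null sequence $\tau'(i)=\max(\{\tau(n):f(n)=i\}\cup\{1/(i+1)\})$, noting that $\tau'\circ f\ge\tau$.
\end{proof}

Fix a local norm. For positive infinitesimals $s$ and $t$ let
\[
\rho(u;s,t)=\inf\{\|c\|+\|c'\|: u=cs+c't\text{ and }c,c'\text{ are infinitesimal}\}.
\]
This is a seminorm in $u$ on the real vector space $\{u:u\ll\max(s,t)\}$. A \emph{nest} is a sequence $(u_\alpha,t_\alpha)_{\alpha<\omega_1}$ of pairs of infinitesimals such that $\tau\le t_\beta\ll t_\alpha$ and $u_\beta-u_\alpha\ll t_\alpha$ for $\alpha<\beta$. A \emph{limit} of the nest is any $y$ with $y-u_\alpha\ll t_\alpha$ for all $\alpha$. We say that $\sigma\colon\omega\to\omega_1$ \emph{traps} $(u,t)$ if for some integer $C$ and all $k\ge1$
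\begin{equation}\label{E.trap}
\rho(u-u_{\sigma(k)};t_{\sigma(k)},t)\le C\qquad\text{and}\qquad\|t_{\sigma(k)}^k\|\le C^k\|t^k\|.
\end{equation}
Comparing infinitesimals through the norms of their powers is an idea of Woodin (see \cite{DW:Ind}).

\begin{lemma}\label{L.trap}
\begin{enumerate}
\item If $\tau\le t\ll u-u'\ll1$, then no $\sigma$ traps both $(u,t)$ and $(u',t)$.
\item If $\sigma$ traps a term of the nest, then it traps all earlier terms.
\item If the nest has a limit, then some $\sigma$ traps all of its terms.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise let $w=u-u'$ and $\varepsilon=t/w$. For every $k$ we have $w(1-c'\varepsilon)=c\,t_{\sigma(k)}$, where $\|c\|$ and $\|c'\|$ are bounded independently of $k$. Since $\|\varepsilon^j\|^{1/j}\to0$, the Neumann series bounds the inverse of $1-c'\varepsilon$ in the unitized completion, again independently of $k$. So there are constants such that
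\[
\|w^k\|\le C_1^k\|t_{\sigma(k)}^k\|\le C_2^k\|t^k\|\le C_2^k\|\varepsilon^k\|\,\|w^k\|.
\]
As $|w|\ge\tau$ we have $\|w^k\|>0$, and for large $k$ this is absurd.

(2) For $\alpha<\beta$, both $t_\beta$ and $u_\alpha-u_\beta$ are infinitesimal multiples of $t_\alpha$. Substitute these in \eqref{E.trap}.

(3) Let $y$ be a limit. There are $n$ and an uncountable $S$ such that $\|(y-u_\alpha)/t_\alpha\|\le n$ and $\|\tau^2/t_\alpha\|\le n$ for $\alpha\in S$. Then $\inf_{\alpha\in S}\|t_\alpha^k\|\ge n^{-k}\|\tau^{2k}\|>0$. Choose $\sigma(k)\in S$ so that $\|t_{\sigma(k)}^k\|$ is at most twice this infimum. Since $\rho(u_\beta-u_\alpha;t_\alpha,t_\beta)\le2n$ for $\alpha,\beta\in S$, all terms indexed by $S$ are trapped. Apply (2).
\end{proof}

\section{Tame extensions}\label{S.tame}

In this section fields are ordered and valuation rings are convex. Dividing a linear relation by its largest coefficient shows that
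\begin{equation}\label{E.breadth}
\parbox{0.8\textwidth}{in a linearly dependent finite set of vectors, one vector is an $\cO$-linear combination of the others.}
\end{equation}

\begin{definition}
An extension $K'$ of a valued field $K$ is \emph{tame} if for every $d$ and $z\in(K')^d$ there is a countable family $\cZ(z)$ of finite subsets of $K^d$ such that
\begin{enumerate}
\item $z$ is in the $\cO$-span of every $Z\in\cZ(z)$, and
\item if $b\in K^d$ and $b\cdot z\in\cO$, then $b\cdot Z\subseteq\cO$ for some $Z\in\cZ(z)$.
\end{enumerate}
\end{definition}

This has nothing to do with tame ramification. Tameness is transitive: replace each vector $\zeta$ in $Z$ by a member of $\cZ(\zeta)$, in all possible ways.

\subsection{Power series}
Let $S$ be the lexicographically ordered set of functions $\omega_1\to2$ that take the value $1$ for a last time. Let $G$ be the lexicographically ordered group of real functions on $S$ with countable well-ordered support. This is a divisible $\eta_1$-group. For a field $F$, let $F((G))$ denote the field of Hahn series with \emph{countable} support. Esterle proved in ZFC that the valuation ring of $\C((G))$ has a submultiplicative norm (\cite{Es}; see \cite{DW:Super} or \cite[\S5.7]{Da:Book}).

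\begin{prop}\label{P.embed}
Let $K$ be a real closed valued field. Assume that a subfield $\kk$ of cardinality $2^{\aleph_0}$, with $\R\subseteq\kk\subseteq\cO$, maps onto the residue field. Assume that $K$ is the union of a continuous chain $(K_\xi)_{\xi<\omega_2}$ of real closed subfields of cardinality $\aleph_1$, closed under the residue map $\cO\to\kk$, and that each $K_{\xi+1}$ is tame over $K_\xi$. Then $\fm+i\fm$ has a submultiplicative norm.
\end{prop}

\begin{proof}
The field $\C((\Q))$ is algebraically closed, of transcendence degree $2^{\aleph_0}$ over $\C$, so $\kk[i]$ embeds into it over $\C$. Also the lexicographic product $G\times\Q$ embeds into $G$, because $S$ with a new last point embeds into $S$. By Esterle's theorem it is therefore enough to embed $K$ into $\kk((G))$ over $\kk$. Below, subfields are closed under the residue map, and an \emph{embedding} preserves the order and the valuation ring and fixes the elements of $\kk$ in its domain.

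First, an embedding of a countable subfield extends to every larger countable real closed subfield $L$. This is the usual argument from \cite{Kap:Max}. Taking real closures as we go, adjoin the elements of $L\cap\kk$, and then the remaining elements one at a time. An element with a new value can be sent to a monomial, since $G$ is $\eta_1$. An element generating an immediate extension is a pseudolimit of a countable sequence of transcendental type. The image of this sequence has a pseudolimit in the Hahn field over a countable subgroup of $G$. In particular $K_0$ has an embedding.

It remains to extend an embedding $e$ of $M=K_\xi$ to $K_{\xi+1}$. Write $K_{\xi+1}$ as the union of a continuous chain of its traces $L_\alpha$, $\alpha<\omega_1$, on countable elementary submodels containing both fields. Each $L=L_\alpha$ has the following properties.
\begin{enumerate}
\item[(a)] $L$ and $M$ are linearly disjoint over $L\cap M$.
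\item[(b)] Every nonzero element of the ring $M[L]$ is $m\ell u$, where $m\in M$ and $\ell\in L$ are positive and $u\in M[L]$ is a unit of $\cO$.
\item[(c)] The ring $M[L]\cap\cO$ is generated by $M\cap\cO$ and $L\cap\cO$.
\end{enumerate}
Here (a) is by elementarity. So is (b), since the values of a finite-dimensional $M$-space meet finitely many cosets of the value group of $M$. For (c), let $b\in M^d$, $z\in L^d$ and $b\cdot z\in\cO$. Take $Z\in\cZ(z)$ with $b\cdot Z\subseteq\cO$. We may assume $Z\subseteq(L\cap M)^d$ and, by \eqref{E.breadth}, that $Z$ is linearly independent. The coordinates of $z$ with respect to $Z$ then lie in $L\cap\cO$.

Suppose an embedding $e'$ of $L$ agrees with $e$ on $L\cap M$. By (a) the two define a ring homomorphism on $M[L]$. By (c) it maps $M[L]\cap\cO$ into $\cO$ and preserves residues. By (b), and (c) applied to $m\ell$ or its inverse, it extends to an embedding of the compositum $ML$. The residues of $ML$ lie in the compositum of $M\cap\kk$ and $L\cap\kk$.

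Now, given an embedding of $ML_\alpha$ extending $e$, extend its restriction to $ML_\alpha\cap L_{\alpha+1}$ to $L_{\alpha+1}$ and combine the result with $e$. Start in the same way from $M\cap L_0$, and take unions at limits.
\end{proof}

\subsection{Ultrapowers}
A \emph{system} consists of ultrafilters $\cV$ and $\cW_k$, $k<\omega$. Its field is the ultraproduct of valued fields
\[
K=\textstyle\prod_\cV\R_{\cW_k}.
\]
It is a quotient of $\R^{\omega\times\omega}$, and its subfield $\R_\cV$ maps onto its residue field. Let $\iota$ be the class of $(1/(n+1))_n$ in $\R_{\cW_k}$. For $f\in\omega^\omega$ we have the element $\iota^f=(\iota^{f(k)})_k$ of $K$.

Consider a model of ZFC and a ccc extension of it. Members of the smaller model are called \emph{old}. Every countable set of old objects is covered by an old countable set, and we use this without comment. If $\cW\subseteq\cW'$ are ultrafilters of the smaller and the larger model, write $\cW\tm\cW'$ when $\R_{\cW'}$ is tame over $\R_\cW$. Each ultrapower is computed in its own model.

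\begin{lemma}\label{L.ultra}
Assume $\cW\tm\cW'$ and $z\in\R_{\cW'}^d$.
\begin{enumerate}
\item Every infinite integer of $\R_{\cW'}$ lies between two old infinite integers. The same holds for $\R_{\cV'}$ if a system $(\cV',\cW'_k)$ extends an old system and its field is tame over the old field.
\item The set $\{b\in\R_\cW^d:b\cdot z>0\}$ is a countable union of semialgebraic subsets of $\R_\cW^d$.
\item If $E\subseteq\R_\cW^d$ is old and $E\cdot z\subseteq\cO$, then $E\cdot Z\subseteq\cO$ for some $Z\in\cZ(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We treat systems; for $\cW'$ replace $\iota$ by $1/2$. Let $f$ be an infinite integer. We may take the members of $\cZ(\iota^f)$ to be singletons $\{\zeta\}$. By saturation there is an old $g$ with $\iota^g/\zeta\in\fm$ for all of them. Then $\iota^{-g}\iota^f\notin\cO$, so $f<g$. Likewise there is an old infinite $g$ with $\iota^{-g}/\zeta\in\fm$ for all $\{\zeta\}\in\cZ(\iota^{-f})$, and then $g<f$.

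(2) There are finitely many $\ell>0$ such that every nonzero $b\cdot z$ is $m\ell$ times a unit, for one of them and an old $m>0$. For each such $\ell$ and $Z\in\cZ(z/\ell)$ write $z/\ell=\sum_{\zeta\in Z}\lambda_\zeta\zeta$ with $\lambda_\zeta\in\cO$. Let $\Pi\subseteq\R^Z$ be a compact rational box on which $p\mapsto\sum\st(\lambda_\zeta)p_\zeta$ is positive. The set in question is the union of the sets $\{b:(\exists m>0)\ (b\cdot\zeta/m)_{\zeta\in Z}\in\Pi\}$, with $\Pi$ interpreted in $\R_\cW$.

(3) If $E$ is finite, its real linear span is covered by countably many subspaces $\{b:b\cdot Z\subseteq\cO\}$. The old reals are uncountable, so one of these includes $E$.

If there were a counterexample, there would be one that is a countably generated $\cO$-module in the smaller model. By \eqref{E.breadth}, $E/\fm E$ has dimension at most $d$. So $E$ is generated by a finite set and an old sequence $(b_i)$ with all $b_i\cdot z$ infinitesimal. Choose representing sequences. By overspill and (1) there is an old infinite $H$ such that, for $\cW'$-many $n$, $|b_i(n)\cdot z(n)|\le1$ for all $i\le H(n)$. From $\{b_i(n):i\le H(n)\}$ select a basis of its span with maximal volume. By Cramer's rule this yields at most $d$ old vectors $b$, with $b\cdot z\in\cO$, whose $\cO$-span contains every $b_i$. We are back in the finite case.
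\end{proof}

The conclusion of (1) preserves selectivity. Indeed, if $g_0\le f\le g_1$ with $g_0,g_1$ old and infinite, then the old ultrafilter has a set on which $n<n'$ implies $g_1(n)<g_0(n')$. By \eqref{E.nc} it also preserves nonisomorphism of selective ultrafilters.

\section{Strips}\label{S.strips}

The three lemmas of this section involve no forcing. The first is a variant of Keisler's construction of smooth measures (\cite{Ke}).

\begin{lemma}\label{L.thin}
Let $\mathbb B$ be an ultraproduct of Boolean algebras and $a\in\mathbb B$. Let $\mathcal C$ be an internal set of pairs $(c^+,c^-)$ of disjoint elements. Assume there is $m$ such that for any $m$ pairs one of the $2^m$ meets $c_1^\pm\wedge\dots\wedge c_m^\pm$ is zero. Let $\Sigma$ be a countable atomless poset, and $q\mapsto\hat q$ a monotone map into $\mathbb B$ that sends incompatible elements to disjoint ones. Call $q$ \emph{full} if $a\wedge\hat r\ne0$ for all $r\le q$.

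Then there is $a'\le a$ such that every full $q$ satisfies $a'\wedge\hat q\ne0$ and has a finite set $F(q)$ of extensions with the following property. For every pair in $\mathcal C$ there is $r\in F(q)$ such that $a'\wedge\hat r$ is disjoint from $c^+$ or from $c^-$.
\end{lemma}

\begin{proof}
Fix a full $q$. Take a longest list of pairs all of whose meets $c=c_1^\pm\wedge\dots\wedge c_j^\pm$ satisfy $a\wedge\hat r\wedge c\ne0$ for all $r\le q$. It has length $j<m$. For every pair in $\mathcal C$ there are $r\le q$ and such a meet $c$ with $a\wedge\hat r\wedge c$ disjoint from one side of the pair. By saturation finitely many $(r_i,c_i)$ suffice, and by extending them we make the $r_i$ pairwise incompatible. Let $F(q)$ consist of the $r_i$, and remove every $\hat r_i\setminus c_i$ from $a$. All full elements remain full. Repeat this for each full $q$ in turn, and obtain $a'$ below the resulting decreasing sequence by saturation.
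\end{proof}

A \emph{line} is a function $l(x)=a+bx$. It is identified with its graph, and also with $(a,b)\in\R^2$. The next argument is modeled on the proofs that measurable solutions of functional equations are continuous (see \cite{Ja}).

\begin{lemma}\label{L.lines}
Let $F$ be a field with the topology of a nontrivial non-archimedean valuation. Let $\cG$ be comeager in a nonempty open set $\cL$ of lines, $\beta\colon\cG\to F^n$ continuous, and $I$ an open interval. For $P\in I\times\R$ let $E(P)$ be the span of $\{\beta(l):P\in l\in\cG\}$. Then there is $l_0\in\cG$ such that the set of $P$ lying on a line of $\cL$ and satisfying $\beta(l_0)\in E(P)$ is somewhere dense.
\end{lemma}

\begin{proof}
We consider only points of the open set $(I\times\R)\cap\bigcup\cL$. Call $P$ \emph{generic} if $\cG$ is dense in $\{l\in\cL:P\in l\}$. The lines crossing a given line are parametrized by the crossing point and the slope. So, by the Kuratowski--Ulam theorem, generic points are dense on \emph{every} line.

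Take a generic $P_0$ with $\dim E(P_0)$ maximal, and a basis $\beta(l_1),\dots,\beta(l_r)$ with $P_0\in l_i$. Through each generic $P$ near $P_0$ there pass lines of $\cG$ near the $l_i$. Hence, on the generic points of some open $O\ni P_0$, the map $E$ has constant dimension and is continuous into the Grassmannian.

For every $l\in\cL$ meeting $O$ let $S(l)$ be the intersection of $E(P)$ over generic $P\in l\cap O$. Suppose $\dim S(l)$ is minimal, and write $S(l)=E(P_1)\cap\dots\cap E(P_j)$. Each $l'$ near $l$ has generic points $P_i'$ near $P_i$. The space $\bigcap E(P_i')$ has dimension at most $\dim S(l)$, so it equals $S(l')$. Kernels of matrices of constant rank vary continuously, and therefore $S(l')$ is near $S(l)$. Thus $S$ is continuous on a nonempty open set of lines. The Grassmannian is totally disconnected, so $S$ is constant on a disc $\cL'$. If $l_0\in\cG\cap\cL'$ then $\beta(l_0)\in S(l_0)$, and $\beta(l_0)\in E(P)$ for all generic $P\in O\cap\bigcup\cL'$.
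\end{proof}

Let $\Omega=\Omega_0\times(0,1)$ with $\Omega_0$ Polish, and let $x(p)$ be the last coordinate of $p\in\Omega$. The letters $J$, $U$ and $\cL,\cN$ range over nonempty open subsets of $\Omega$, of $\Omega\times\R$ and of the space of lines, respectively. A \emph{strip} is an open set of the form
\[
J*\cN=\{(p,l(x(p))):p\in J,\ l\in\cN\}.
\]
Let $L$ be a valued field whose value group is divisible and written multiplicatively, and let $F$ be a finite-dimensional $L$-space. Suppose that for every $U$ we have a seminorm $|\cdot|_U$ on $F$ of the form $\max_i|\phi_i(\cdot)|$, for finitely many linear functionals $\phi_i$, and that it increases with $U$. By Gaussian elimination such a seminorm has an orthonormal basis modulo its kernel, and attains a minimum on each affine subspace. We say that $|f|\le e$ \emph{densely on} $U$ if the union of all $U'\subseteq U$ with $|f|_{U'}\le e$ is dense in $U$.

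\begin{lemma}\label{L.strips}
Assume that
\begin{enumerate}
\item[(S)] every $U$ includes some $U'$ such that, for all $f$ and $e$, if $|f|\le e$ densely on $U$ then $|f|_{U'}\le e$.
\end{enumerate}
Then for all $J$ and $\cL$ there are $J'\subseteq J$ and $\cL'\subseteq\cL$ such that
\[
|f|_{J'*\cL'}\le|f|_{J*\cN}\qquad\text{for all }f\in F\text{ and }\cN\subseteq\cL'.
\]
\end{lemma}

\begin{proof}
We use induction on $\dim F$, the case $F=0$ being trivial. Assume the conclusion fails for $(J,\cL)$. It then fails for all smaller pairs. Fix a hyperplane $F'$ and a coset $A\ne F'$ of it. By induction, after shrinking $\cL$ to a disc, there is $J_1\subseteq J$ such that $x(J_1)$ is an interval and
\begin{equation}\label{E.ind}
\|g\|:=|g|_{J_1*\cL}\le|g|_{J*\cN}\qquad(g\in F',\ \cN\subseteq\cL).
\end{equation}
From now on $U\subseteq J_1*\cL$ and $\cN\subseteq\cL$. Let $o(U)=\min_{f\in A}|f|_U$.

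\emph{Step 1. For every $U$, the union of those $\cN$ for which some $f\in A$ has $|f|_{J*\cN}<o(U)$ is dense in $\cL$.}

Let $\mathcal D$ be the closure of this union in $\cL$. Suppose $J''\subseteq J_1$, $\cL''\subseteq\cL$ and $J''*\cL''\subseteq U$. Apply the inductive hypothesis to $F'$ and $(J'',\cL'')$ to get $(J',\cL')$. By our assumption there are $f$ and $\cN\subseteq\cL'$ with $e:=|f|_{J*\cN}<|f|_{J'*\cL'}$. Then $f\notin F'$, and we may assume $f\in A$. If some $f'\in A$ had $|f'|_U\le e$, we would get $|f-f'|_{J'*\cL'}\le|f-f'|_{J''*\cN}\le e$ and so $|f|_{J'*\cL'}\le e$. Therefore $e<o(U)$.

We have shown that $l\in\mathcal D$ whenever $l\in\cL$ and $(p,l(x(p)))\in U$ for some $p$. The same argument applies to $J_1*\cN$ for any $\cN$ in the union, and $o(J_1*\cN)<o(U)$. Hence $\mathcal D$ contains each line of $\cL$ that crosses a member of $\mathcal D$ over $x(J_1)$. Two such crossings lead from a line to any nearby line. So $\mathcal D$ is open, and $\mathcal D=\cL$.

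Let $\Delta$ be the set of values that are at least some $o(U)$. By Step 1 it has no least element. It has countable coinitiality, since $\Omega\times\R$ has a countable base. For $e\in\Delta$ call $(\cN,f)$ an \emph{$e$-pair} if $f\in A$ and $|f|_{J*\cN}\le e$. The union $\cG_e$ of the sets $\cN$ occurring in $e$-pairs is dense and open in $\cL$. By (S),
\begin{equation}\label{E.none}
\parbox{0.8\textwidth}{there is no $U$ such that for every $e\in\Delta$ some $f\in A$ satisfies $|f|\le e$ densely on $U$.}
\end{equation}
Let $H=\{c:c\Delta=\Delta\}$, a convex subgroup of the value group.

\emph{Step 2. For every $U$ there is $c\in H$ such that $\|g\|\le c|g|_U$ for all $g\in F'$.}

Otherwise, using an orthonormal basis for $|\cdot|_U$, we find $g_1\in F'$ such that $\|g_1\|=1$ and $|g_1|_U$ is below all of $H$. There is then $e\in\Delta$ such that $e|g_1|_U$ is below all of $\Delta$. Let $F''\subseteq F'$ be the kernel of a defining functional of $\|\cdot\|$ that attains $\|g_1\|$. Thus $\|\lambda g_1+g\|\ge|\lambda|$ for $g\in F''$. Choose an $e$-pair $(\cN,f_1)$ and $J_2\subseteq J_1$ with $J_2*\cN\subseteq U$. The inductive hypothesis for $Lf_1+F''$ and $(J_2,\cN)$ gives $(J',\cL')$.

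For $e'\le e$ in $\Delta$ take an $e'$-pair $(\cN',f)$ with $\cN'\subseteq\cL'$, and write $f=f_1+\lambda g_1+g$ with $g\in F''$. By \eqref{E.ind}, $|\lambda|\le\|f-f_1\|\le e$. Hence $|\lambda g_1|_U<e'$ and
\[
o(J'*\cL')\le|f_1+g|_{J'*\cL'}\le|f_1+g|_{J_2*\cN'}\le e'.
\]
So $\Delta$ has a least element, a contradiction.

\emph{Step 3. Some coset of $H$ is coinitial in $\Delta$.}

Choose $\cL_1,\cL_2\subseteq\cL$ so that every line of $\cL_1$ crosses every line of $\cL_2$ over $x(J_1)$. Apply (S) to $U=J_1*\cL_2$, and let $e_0=o(U')$. Given $e\le e_0$ in $\Delta$, fix an $e$-pair $(\cN,f)$ with $\cN\subseteq\cL_1$. If $(\cN',f')$ is an $e$-pair with $\cN'\subseteq\cL_2$, the strips $J_1*\cN$ and $J_1*\cN'$ intersect. Step 2 for their intersection gives $\|f-f'\|\le ce$, and so $|f|_{J_1*\cN'}\le ce$, for some $c\ge1$ in $H$. If $e_0/e\notin H$, it follows that $|f|\le\sqrt{ee_0}<e_0$ densely on $U$. This contradicts the choice of $U'$. Hence $e\in He_0$.

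\emph{Step 4.} Multiplying $A$ by a scalar, assume that $H$ is coinitial in $\Delta$. Then $H$ is nontrivial and has countable coinitiality. Coarsen the valuation by $H$. The residue field of the coarsening carries a valuation with value group $H$; let $\hat L$ be its completion.

Fix a $1$-pair $(\cN_*,f_*)$ and an orthonormal basis $g_1,\dots,g_r$ of $F'$ modulo the kernel of $\|\cdot\|$. If $(\cN,f)$ is an $e$-pair with $e\le1$ and $\cN\subseteq\cN_*$, then \eqref{E.ind} gives $f=f_*+\sum\lambda_ig_i$ modulo this kernel, with $|\lambda_i|\le1$. If two $e$-pairs have intersecting sets of lines, their coefficients differ by at most $e$. So at each line $l$ of the comeager set $\cG=\cN_*\cap\bigcap_e\cG_e$ the vectors $(1,\lambda_1,\dots,\lambda_r)$ converge to some $\beta(l)\in\hat L^{r+1}$, and $\beta$ is continuous.

Lemma~\ref{L.lines} gives $l_0$ and an open $O\subseteq x(J_1)\times\R$, covered by the lines of $\cN_*$, in which densely many $P$ satisfy $\beta(l_0)=\sum_jc_j\beta(l_j)$ for some lines $l_j\in\cG$ through $P$. Let $e\le1$ be in $H$, and let $f$ come from an $e$-pair around $l_0$. Given such a $P$, approximate $c_j$ within $e$ by $c_j'\in L$. Take $e'$-pairs $(\cN_j,f_j)$ around $l_j$, where $e'$ is so small that all $|c_j'|e'\le e$. The coordinates of $f-\sum c_j'f_j$ with respect to $f_*,g_1,\dots,g_r$ have values at most $e$. Therefore $|f|_{U}\le e$ for $U=\bigcap_jJ_1*\cN_j$. This set contains all $(p,w)$ with $p\in J_1$ and $(x(p),w)=P$. So $|f|\le e$ densely on $\{(p,w):p\in J_1,\ (x(p),w)\in O\}$. As $e$ was arbitrary, this contradicts \eqref{E.none}.
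\end{proof}

\section{Forcing iteration}\label{S.iteration}

\subsection{Requirements}
Work over $V_0=L$. Fix a $\square_{\omega_1}$-sequence $(C_\lambda)$ and a $\diamondsuit$-sequence on $\{\delta<\omega_2:\cf\delta=\omega_1\}$. Limit points of $C_\lambda$ below $\lambda$ have cofinality $\omega$.

We define a finite support iteration $(\bbP_\xi)_{\xi\le\omega_2}$, with generic filters $G_\xi$ and models $V_\xi=V_0[G_\xi]$. The iterand at $\xi$ is $\bbT^\xi\times\Fn(\omega_1,2)$. The poset $\bbT^\xi$ is either trivial or an ordering of a subset of $\omega^{<\omega}\times\omega_1$, and we use conditions whose coordinates are check names. The iteration will be ccc, so CH holds in $V_\xi$ for $\xi<\omega_2$.

For each $\xi<\omega_2$ not of cofinality $\omega$ we also define a system $(\cV^\xi,\cW_k^\xi)$ in $V_\xi$, with field $K_\xi$. The system in $V_0$ consists of pairwise nonisomorphic selective ultrafilters. We require the following for $\eta<\xi$, whenever the objects are defined.
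\begin{enumerate}
\item[(I1)] $\cV^\eta\subseteq\cV^\xi$, $\{k:\cW_k^\eta\tm\cW_k^\xi\}\in\cV^\xi$, and $\cW_k^0\tm\cW_k^\xi$ for all $k$.
\item[(I2)] $K_\xi$ is tame over $K_\eta$.
\item[(I3)] If $\cf\lambda=\omega$ and $\mu<\lambda$ is a limit point of $C_\lambda$, then $\cW_k^{\mu+1}\tm\cW_k^{\lambda+1}$ for all $k$.
\item[(I4)] For all $\xi\le\omega_2$, $\bbP_\xi$ is ccc. If $\eta<\xi$ is zero or a successor, every real of $V_\xi$ belongs to an extension of $V_\eta$ by a countable poset.
\end{enumerate}
By the remark after Lemma~\ref{L.ultra}, each system consists of pairwise nonisomorphic selective ultrafilters. If $\cf\delta=\omega_1$, let $\cV^\delta$ be the union of the earlier $\cV^\eta$, and let $\cW_k^\delta$ be the union of $\cW_k^{\mu+1}$ over the limit points $\mu$ of $C_\delta$. No new reals appear at $\delta$, so (I1) and (I2) persist.

At such a $\delta$ we read the $\diamondsuit$-sequence as a name for a quadruple $(\cY,\tau,\|\cdot\|,\rho)$ in $V_\delta$, the \emph{guess}. Here $\cY$ should be an ultrafilter, $\tau$ a positive null sequence, and the other two entries $[0,\infty]$-valued functions with the domains of \S\ref{S.local}. We call $\delta$ a \emph{window stage} if $\cY=\cV^\delta$, and a \emph{tower stage} if $\cV^\delta$ is not an image of $\cY$. All other stages are \emph{ordinary}. The poset $\bbT^\xi$ is nontrivial only at tower stages.

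The guess is \emph{correct} if it is the restriction to $V_\delta$ of the data of a local norm in $V_{\omega_2}$. At a window stage we also demand that the ultrafilter of this norm includes $\cV^{\delta+1}$. The last requirement is
\begin{enumerate}
\item[(I5)] If the guess at a window or tower stage $\delta$ is correct, then $V_{\delta+1}$ contains a nest with a limit, such that no $\sigma\in V_{\delta+1}$ traps all of its terms. The family of all quantities in \eqref{E.trap}, for terms $(u,t)$ of the nest, belongs to $V_{\delta+1}$.
\end{enumerate}

\subsection{Extending ultrafilters}\label{S.extend}
In $V_{\xi+1}$ we first choose the $\cW_k^{\xi+1}$ and then $\cV^{\xi+1}$. One procedure serves for both. Using Cohen reals to extend an ultrafilter so that the new elements of the ultrapower are countably determined is the method of \cite{Wo}.

We are given a nondecreasing, possibly constant, sequence of ordinals $\eta_j\le\xi$ not of cofinality $\omega$. Now \emph{old} means belonging to some $V_{\eta_j}$. There are two cases.
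\begin{enumerate}
\item[(W)] The old ultrafilter is $\bigcup_j\cW_k^{\eta_j}$, the union of a $\tm$-chain. Put $F_n=\R$ and $B_n=[-1,1]$.
\item[(V)] The old ultrafilter is $\bigcup_j\cV^{\eta_j}$, and for every $j$ the set $A_j=\{n:\cW_n^{\eta_j}\tm\cW_n^{\xi+1}\}$ includes one of its members. Put $F_n=\R_{\cW_n^{\xi+1}}$ and $B_n=\cO$.
\end{enumerate}
Let $z\in\prod_nF_n^d$. For an old sequence $b$ of vectors and an old sequence $E$ of sets of vectors let
\[
X_b=\{n:|b_n\cdot z_n|<1\},\qquad X_E=\{n:E_n\cdot z_n\subseteq B_n\}.
\]
In case (V) these are well defined modulo the old ultrafilter. We write $b\in E$ if $b_n\in E_n$ on a set in the old ultrafilter. The following is clear in case (W), where we put $A_j=\omega$, and follows from Lemma~\ref{L.ultra}(2) for $(1,z_n)$ in case (V):
\begin{equation}\label{E.code}
\parbox{0.8\textwidth}{for $n\in A_j$, the vectors $b\in V_{\eta_j}$ with $|b\cdot z_n|<1$ form a countable union of semialgebraic sets from $V_{\eta_j}$, and so do those with $|b\cdot z_n|>1$.}
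\end{equation}
An ultrafilter extending the old one \emph{resolves} $z$ if there is a countable set $\cE$ of old sequences such that it contains $X_E$ for all $E\in\cE$, and every old $b$ for which it contains $X_b$ belongs to some $E\in\cE$.

\begin{lemma}\label{L.resolve}
If an ultrafilter resolves every $z$, then the ultraproduct of the $F_n$ by it is tame over each of the old ultraproducts.
\end{lemma}

\begin{proof}
By transitivity it suffices to prove tameness over their union. We first check that every $f\in\omega^\omega$ with positive values has an old upper bound. In case (W) resolve $z_n=1/f(n)$ and let $g_E(n)=\sup\{|b|:b\in E_n\}$. In case (V) resolve $z_n=\iota^{f(n)}$ and let $g_E(n)=\sup\{m:\iota^{-m}\in E_n\}$. Each $g_E$ is old and at most $f$, and every old $g<f$ is at most some $g_E$. By Lemma~\ref{L.ultra}(1), some $g\in V_0$ exceeds all the $g_E$. Then $g\ge f$.

Now let $\cE$ witness that $z$ is resolved, and let $E\in\cE$. We find an old finite $Z$ with $z$ in its $\cO$-span and $E\cdot Z\subseteq\cO$.

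In case (W), let an old $g$ bound the coordinates of $z$. The set of all $\zeta\in[-g(n),g(n)]^d$ with $E_n\cdot\zeta\subseteq[-1,1]$ is compact and has an old code. Select from it an old basis $Z_n$ of its span with maximal volume.

In case (V), Lemma~\ref{L.ultra}(3) gives old lists $(Z_{n,i})_{i<\omega}$ and a function $f$ such that, on a set in the ultrafilter, $z_n$ is in the $\cO$-span of $Z_{n,f(n)}$ and $E_n\cdot Z_{n,f(n)}\subseteq\cO$. Let $g\ge f$ be old. Take the union of all $Z_{n,i}$ with $i\le g(n)$ and $E_n\cdot Z_{n,i}\subseteq\cO$, and reduce it to at most $d$ vectors by \eqref{E.breadth}.

Finally, if $b\cdot z\in\cO$ then $X_{b/g}$ is in the ultrafilter for an old unit $g$. This is a constant in case (W) and an element of $\omega^\omega$ in case (V). So the sets $Z$ form a family $\cZ(z)$.
\end{proof}

For a filter $\cH$, a set is \emph{positive} if it meets every member of $\cH$, and $X\subseteq_\cH Y$ means that $X\setminus Y$ is not positive.

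\begin{lemma}\label{L.extend}
Write $V_{\xi+1}$ as an extension of a model $N\supseteq V_\xi$ by $\Fn(\omega_1,2)$. Let $\cH$ be a proper filter that includes the old ultrafilter and is generated by a family in $N$. Assume that in $V_{\xi+1}$
\begin{enumerate}
\item[(L)] for every $z$ and positive $X$ there are a positive $X'\subseteq X$ and a countable set $\cE$ of old sequences such that $X'\subseteq_\cH X_E$ for all $E\in\cE$, and every old $b$ with $X\subseteq_\cH X_b$ belongs to some $E\in\cE$.
\end{enumerate}
Then $\cH$ extends to an ultrafilter of $V_{\xi+1}$ that resolves every $z$.
\end{lemma}

\begin{proof}
A decreasing sequence of positive sets $X_i$ has a positive pseudointersection, namely $\bigcup_i(X_i\cap n_i)$ for a sequence $(n_i)$ Cohen over an intermediate model containing $(X_i)$. By CH it is therefore enough to show that, given $z$, every positive $X$ has a positive subset such that all ultrafilters containing it and $\cH$ resolve $z$.

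Say that $Y$ \emph{decides} $b$ if $Y\subseteq_\cH X_b$ or $Y\subseteq_\cH\omega\setminus X_b$. In $d$ dimensions, $2m$ hyperplanes determine $O(m^d)$ faces, and no new faces appear over an ordered extension field. So for a fixed large $m$ and any $m$ old sequences $b$, one of the $2^m$ Boolean combinations of the sets $X_b$ is disjoint from a member of the old ultrafilter. Given a positive $Y$, take a longest list of sets $X_b$ all of whose Boolean combinations meet $Y$ positively. We obtain finitely many positive subsets of $Y$ such that each old $b$ is decided by one of them.

Let $\cS$ be a countable family of positive subsets of $X$, closed under this operation and under the operation $Y\mapsto Y'$ of (L). Order it by $\subseteq_\cH$. Use one of the Cohen reals to choose a filter $\Gamma$ on $\cS$, generic over an intermediate model that contains $\cS$ and the countable families in \eqref{E.code}. Each old $b$ is then decided by some $Y\in\Gamma$. If $Y\subseteq_\cH X_b$, genericity gives $Y_1\subseteq_\cH Y$ in $\cS$ with $Y_1'\in\Gamma$, and $b$ belongs to a member of the set $\cE$ attached to $Y_1$. So any positive pseudointersection of $\Gamma$ inside $X$ is as required.
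\end{proof}

\subsection{Ordinary stages}\label{S.ordinary}

\begin{lemma}\label{L.ordinary}
Assume that for each $j$, every real of $V_{\xi+1}$ lies in an extension of $V_{\eta_j}$ by a countable poset. Then \textup{(L)} holds for the filter generated by the old ultrafilter.
\end{lemma}

\begin{proof}
Take $X'=X$. For each $j$, the set $X\cap A_j$ and the families in \eqref{E.code} belong to some $V_{\eta_j}[\Gamma_j]$, where $\Gamma_j$ is generic for a countable poset. For $q\in\Gamma_j$ let $E^{j,q}_n$ consist of the vectors $b\in V_{\eta_j}$ for which $q$ forces that $n\in X\cap A_j$ implies $|b\cdot z_n|<1$. The inequality is expressed by means of these families. Then $X\cap A_j\subseteq X_{E^{j,q}}$. Suppose $X\cap Y\subseteq X_b$ with $Y$ in the old ultrafilter. Choose $j$ with $Y,b\in V_{\eta_j}$. Some $q\in\Gamma_j$ forces the inclusion on $A_j$, and then $b\in E^{j,q}$.
\end{proof}

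At an ordinary stage $\xi$ we apply Lemmas~\ref{L.resolve}--\ref{L.ordinary} to extend the following ultrafilters to $\cW_k^{\xi+1}$.
\begin{enumerate}
\item If $\cf\xi\ne\omega$, extend $\cW_k^\xi$.
\item If $\cf\xi=\omega$ and the limit points $\mu$ of $C_\xi$ are cofinal in $\xi$, extend $\bigcup_\mu\cW_k^{\mu+1}$.
\item Otherwise let $\eta_0=\mu+1$ for the last limit point $\mu<\xi$ of $C_\xi$, or $\eta_0=0$ if there is none. Continue with successor ordinals $\eta_1<\eta_2<\cdots$ cofinal in $\xi$. Extend $\cW_k^{\eta_j}$, where $j\le k$ is largest such that $\cW_k^{\eta_0}\tm\dots\tm\cW_k^{\eta_j}$.
\end{enumerate}
The hypothesis of Lemma~\ref{L.ordinary} holds in (1) because we add only Cohen reals, and in (2) and (3) by (I4). By (I1) we are now in case (V). Extend $\cV^\xi$, or the union of the earlier $\cV^\eta$ along successor ordinals, in the same way. This secures (I1)--(I3).

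\subsection{Tower stages}\label{S.tower}
Let $\delta$ be a tower stage. We work in $V_\delta$ and omit the superscript $\delta$. For $A\in\cV$ let $\cF_A=\cV\cap\bigcap_{k\in A}\cW_k$. As a countable intersection of P-filters, it is a P-filter.

\begin{lemma}
For some $A\in\cV$, the filter $\cF_A$ is not nearly coherent with $\cY$.
\end{lemma}

\begin{proof}
An ultrafilter extending $\cF_A$ is either $\cV$ or $\lim_{k\to\cX}\cW_k$, for a possibly principal ultrafilter $\cX\ni A$. Since $\cV$ is selective and is not an image of $\cY$, it is not nearly coherent with $\cY$. If $f$ is finite-to-one, the $f(\cW_k)$ are distinct P-points and so contain pairwise disjoint sets. Hence $f(\lim_\cX\cW_k)$ determines $\cX$ and has $\cX$ as an image. So at most one $\cX$ makes $\lim_\cX\cW_k$ nearly coherent with $\cY$, and this $\cX$ is not $\cV$. Take $A\in\cV\setminus\cX$, or $A=\omega$ if there is no such $\cX$.
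\end{proof}

Fix this $A$ and let $\cF=\cF_A$. Let $I_0(n)$ be the set of integers in $[0,\tau(n)^{-1/2}]$. We construct nonempty intervals $I_\alpha(n)\subseteq I_0(n)$ for $\alpha<\omega_1$. A condition of $\bbT$ is a pair $(s,\alpha)$, where $s$ is a finite sequence with $s(n)\in I_0(n)$. Let $(s',\beta)\le(s,\alpha)$ if
\begin{itemize}
\item $\beta\ge\alpha$ and $s'\supseteq s$,
\item $s'(n)\in I_\alpha(n)$ for $|s|\le n<|s'|$, and
\item $I_\beta(n)\subseteq I_\alpha(n)$ for $n\ge|s'|$.
\end{itemize}
Let $\bbT_\alpha$ and $\bbT_{<\alpha}$ consist of the conditions with second coordinate equal to $\alpha$ and less than $\alpha$. The generic sequence is denoted by $y$. This is a relative of the posets in Shelah's oracle-cc method (\cite[Chapter IV]{Sh}).

We also choose increasing successor ordinals $\xi_\alpha$ cofinal in $\delta$, and $h_\alpha,g_\alpha\in\omega^\omega$ with $h_\alpha\to\infty$. The following will hold for $\alpha<\beta$.
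\begin{enumerate}
\item[(T1)] $|I_\alpha(n)|\to\infty$, and $I_\beta(n)\subseteq I_\alpha(n)$ for almost all $n$.
\item[(T2)] $(I_\gamma)_{\gamma\le\alpha}\in V_{\xi_\alpha}$. For each $g\in\omega^\omega\cap V_{\xi_\alpha}$ there are infinitely many $n$ such that $I_\beta=I_\alpha$ on $[n,g(n))$.
\item[(T3)] $\{n:I_\beta=I_\alpha\text{ on }[h_\alpha(n),g_\alpha(n))\}\in\cF$.
\item[(T4)] If $\alpha$ is a limit and $\xi=\sup_{\gamma<\alpha}\xi_\gamma$, every dense subset of $\bbT_{<\alpha}$ in $V_\xi$ is predense in $\bbT$.
\end{enumerate}
Note that (T2) implies
\begin{equation}\label{E.seal}
\text{every dense subset of $\bbT_\alpha$ in $V_{\xi_\alpha}$ is predense in $\bbT$.}
\end{equation}
Indeed, let $g(n)$ bound the lengths needed to extend the finitely many stems of length $n$ into the dense set. Given $(s,\beta)$, extend $s$ inside $I_\beta$ up to a large $n$ as in (T2), and then into the dense set.

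By CH we can list all \emph{tasks} of the two kinds described below, each cofinally often. The names in a task mention countably many potential conditions. At step $\alpha$ we consider the $\alpha$th task if these have indices below $\alpha$, and regard its names as names for $\Sigma=\bbT_\alpha\times\Fn(\alpha,2)$.

\subsubsection*{Choice of $h_\alpha$, $g_\alpha$ and $\xi_\alpha$}
A task of the first kind consists of an ultrafilter $\cX\in\{\cV\}\cup\{\cW_k:k\in A\}$, semialgebraic sets $P_{n,i}$, and names for $X\subseteq\omega$ and $J^+,J^-\subseteq\omega^2$. The set $P_{n,i}$ lies in $\R_{\cW_n}^d$ if $\cX=\cV$, and in $\R^d$ otherwise.

Let $\mathbb B$ be the $\cX$-ultrapower of the completion of $\Sigma$. Let $a_n$ be the Boolean value of $n\in X$. For an old sequence $b$ let $c_b^\pm$ be the class of the Boolean values of
\[
(\exists i)\ \big((n,i)\in J^\pm\text{ and }b_n\in P_{n,i}\big).
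\]
If the pairs $(c_b^+,c_b^-)$ satisfy the hypothesis of Lemma~\ref{L.thin}, obtain $a'$, with $a'_n\le a_n$, and the sets $F(q)$. Enumerate $\Fn(\alpha,2)$. Since $\cX$ is a P-point, we can choose $h_\alpha\to\infty$ so slowly, and then $g_\alpha$ so large, that for $\cX$-many $n$
\begin{equation}\label{E.reach}
\parbox{0.8\textwidth}{if $q=((s,\alpha),c)$ is full, $|s|=h_\alpha(n)$, and $c$ is among the first $h_\alpha(n)$ conditions, then all members of $F(q)$, and some extension of $q$ below $a_n'$, have stems of length at most $g_\alpha(n)$.}
\end{equation}
In all other cases let $h_\alpha$ and $g_\alpha$ be the identity. Choose $\xi_\alpha$ so that $V_{\xi_\alpha}$ contains the countably many reals constructed so far, including the set of full conditions.

\subsubsection*{Choice of $I_{\alpha+1}$}
Apply \eqref{E.nc} to functions that eventually bound all $h_\gamma$ from below and all $g_\gamma$ from above, for $\gamma\le\alpha$. Intersect the resulting set with a Cohen set over $V_{\xi_\alpha}$ or with its complement, to get $S\in\cY$. We let $I_{\alpha+1}=I_\alpha$ off $S$. This preserves (T3), and gives (T2) for the pair $\alpha<\alpha+1$. For $\gamma<\alpha$, (T2) follows by using a function $g'\in V_{\xi_\alpha}$ such that every $[n,g'(n))$ includes an interval $[n',g(n'))$ on which $I_\alpha=I_\gamma$.

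Let $\ell(n)=|I_\alpha(n)|$. Choose subintervals $I^0(n)$ and $I^1(n)$ of $I_\alpha(n)$ of equal length, asymptotic to $\ell^{1/4}$, whose left endpoints $m^0$ and $m^1$ are asymptotically $\ell^{3/4}$ apart. Put $u^e=\tau m^e$ and $t_\alpha=\tau\ell^{1/2}$. For $v\in2^S$ let $I^v(n)$ be $I^{v(n)}(n)$ on $S$ and $I_\alpha(n)$ off $S$, and let $e(v)=\lim_\cY v$. We shall put $I_{\alpha+1}=I^v$ and $u_\alpha=u^{e(v)}$ for some $v$. Whatever the choice, $(u_\alpha,t_\alpha)_{\alpha<\omega_1}$ will be a nest with limit $\tau y$ modulo every extension of $\cY$.

A task of the second kind is a name $\dot\sigma$ for a sequence of ordinals below $\alpha$, together with a condition. Extend the condition to $((s,\alpha),c)\in\Sigma$. Let $R^e$ be the Borel set of all $\sigma\in\alpha^\omega$ that trap $(u^e,t_\alpha)$ according to the guess. If the guess is correct, then $R^0\cap R^1=\emptyset$ by Lemma~\ref{L.trap}(1). If these sets intersect, or there is no such task, choose $v$ arbitrarily.

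Otherwise, $\dot\sigma$ is evaluated by a partial Borel function of $y$ and the Cohen generic $\bar c\in2^\alpha$. Let $D^e$ be the preimage of $R^e$. Let $Y_v$ be the compact space of all $(y,\bar c)$ extending $(s,c)$ with $y(n)\in I^v(n)$ for $n\ge|s|$. These spaces are canonically homeomorphic, so the set of $v$ for which $D^1$ is comeager in $Y_v$ is Borel. If $D^{e(v)}$ were comeager in $Y_v$ for all $v$, this set would be $\{v:e(v)=1\}$, which is not Borel. So we can choose $v$ such that $D^{e(v)}$ is meager in some basic open subset of $Y_v$. A code for this meager set will be in $V_{\xi_{\alpha+1}}$. By \eqref{E.seal}, an extension of the given condition forces that $\dot\sigma$ does not trap $(u_\alpha,t_\alpha)$.

\subsubsection*{Limit steps}
Enumerate $\alpha$ as $\{\gamma_j:j<\omega\}$. Let $Y\in\cF$ be almost included in all the sets of (T3) with indices below $\alpha$, and let $D_j=\bigcup_{n\in Y}[h_{\gamma_j}(n),g_{\gamma_j}(n))$. Consider finite sequences of pairs $(\alpha_i,n_i)\in\alpha\times\omega$, increasing in both coordinates and starting with $(0,0)$, such that for $i>0$ the following hold from $n_i$ on:
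\begin{itemize}
\item $I_{\alpha_i}\subseteq I_{\alpha_{i-1}}$ and $|I_{\alpha_i}|>i$;
\item $I_{\alpha_i}=I_{\gamma_j}$ on $D_j$, whenever $j<i$ and $\gamma_j\le\alpha_i$.
\end{itemize}
Such a sequence can be continued by any larger ordinal below $\alpha$ and any sufficiently large integer. Take an infinite sequence generic for this countable poset over some $V_\xi$ that contains the data, with $\sup_{\gamma<\alpha}\xi_\gamma\le\xi<\delta$. Let $I_\alpha=I_{\alpha_i}$ on $[n_i,n_{i+1})$. Then (T1) and (T3) hold by construction, and (T2) by genericity.

For (T4), let $D\in V_\xi$ be dense and open in $\bbT_{<\alpha}$ and let $s$ be a stem. Suppose the sequence has been determined up to $(\alpha_i,n_i)$, with $n_i>|s|$. Extend $s$ inside $I_\alpha$ to $s_1$ of length $n_i$, and take $(s_2,\beta)\le(s_1,\alpha_i)$ in $D$ with $\beta>\alpha_i$. Extend $s_2$ inside $I_\beta$ to a long $s_3$, and continue the sequence by $(\beta,|s_3|)$. Then $(s_3,\alpha)$ extends both $(s,\alpha)$ and $(s_2,\beta)$. Genericity and \eqref{E.seal} give (T4).

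This completes the definition of $\bbT$. The next proof shows that the iteration has a form of the semi-Cohen property of \cite{BJZ}.

\begin{lemma}\label{L.cohen}
Requirement \textup{(I4)} is preserved at all stages.
\end{lemma}

\begin{proof}
Let $\eta\le\xi$ be zero or a successor. In $V_0$, let $N$ be a countable elementary submodel containing $\eta$ and the construction of $\bbP_\xi$. We prove by induction on $\xi$ that $G_\xi\cap N$ is forced to be $V_\eta$-generic for $N\cap(\bbP_\xi/G_\eta)$. For $\eta=0$ this shows that a maximal antichain in $N$ is included in $N$, so $\bbP_\xi$ is ccc. Any real with a name in $N$ then lies in $V_\eta[G_\xi\cap N]$.

Let $\xi$ be a limit, let $D\in V_\eta$ be dense in $N\cap(\bbP_\xi/G_\eta)$, and let $r\in\bbP_\xi/G_\eta$. Choose $\zeta\in N\cap[\eta,\xi)$ above the part of the support of $r$ that lies below $\sup(N\cap\xi)$. By induction some $q\in D$ has $q\restriction\zeta$ compatible with $r\restriction\zeta$. From $\zeta$ on their supports are disjoint, so $q$ is compatible with $r$.

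In passing from $\xi$ to $\xi+1$, the trace of the iterand on $N[G_\xi]$ is $\bbT_{<\alpha}\times\Fn(\alpha,2)$ at a tower stage, and $\Fn(\alpha,2)$ otherwise, where $\alpha=N\cap\omega_1$. We need its dense subsets in $V_\eta[G_\xi\cap N]$ to be predense in the iterand. This is clear in the second case. In the first, $\sup(N\cap\xi)=\sup_{\gamma<\alpha}\xi_\gamma$ by elementarity and the ccc of $\bbP_\xi$. The model $V_\eta[G_\xi\cap N]$ is included in $V_{\sup(N\cap\xi)}$, and (T4) applies.
\end{proof}

By the ccc, the tasks of the second kind account for all $\sigma\in V_{\delta+1}$. So (I5) holds at tower stages.

\begin{lemma}\label{L.frozen}
In $V_{\delta+1}$, property \textup{(L)} holds for the filter generated by $\cW_k$, for $k\in A$. If $\cW_k\tm\cW_k^{\delta+1}$ for all $k\in A$, it also holds for the filter generated by $\cV$.
\end{lemma}

\begin{proof}
Let $\cX$ be the ultrafilter in question, and let $z$ and a positive $X$ be given. By \eqref{E.code} there is a task with a name for $X$, in which $J^+$ and $J^-$ are forced to describe the inequalities $|b\cdot z_n|<1$ and $|b\cdot z_n|>1$, respectively, on a set in $\cX$. The count of faces in the proof of Lemma~\ref{L.extend} shows that Lemma~\ref{L.thin} applies. Suppose the task was considered at step $\alpha$.

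Let $\Gamma$ be the trace of the generic filter on $\Sigma$. Let $X'$ be the set of $n$ such that some member of $\Gamma$ is below $a_n'$. Then $X'\subseteq X$. By \eqref{E.seal}, $\Gamma$ contains a condition that is either full or disjoint from $a$. As $X$ is positive, it contains a full condition $q_0$.

Let $r=((s,\beta),c)\le q_0$ be any condition of the iterand. For $\cX$-many $n$ both (T3) and \eqref{E.reach} apply. For large such $n$, extend $s$ inside $I_\beta$ to $s'$ of length $h_\alpha(n)$, and let $q=((s',\alpha),c\restriction\alpha)$. Then $q$ is full, and each of its extensions in $\Sigma$ with a stem of length at most $g_\alpha(n)$ is compatible with $r$. So some extension of $r$ forces $n\in X'$, and all members of $F(q)$ are compatible with $r$. By density, $X'$ is positive, and for each old $b$ there is $q'\in\Gamma$ such that $a'\wedge q'$ is disjoint from $c_b^+$ or from $c_b^-$.

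For $q'\in\Gamma$ let $E^{q'}_n$ be the set of old vectors whose Boolean value for $J^-$ at $n$ is disjoint from $a_n'\wedge q'$. A true inequality $|b\cdot z_n|>1$ is witnessed by a member of $\Gamma$, so $X'\subseteq_\cX X_{E^{q'}}$. Suppose $X\subseteq_\cX X_b$, and take $q'$ as above. For the same reason $a'\wedge q'$ cannot be disjoint from $c_b^+$. Hence $b\in E^{q'}$.
\end{proof}

Now Lemmas~\ref{L.resolve} and \ref{L.extend} give $\cW_k^{\delta+1}$ for $k\in A$. For $k\notin A$ we discard $\cW_k^\delta$ and extend $\cW_k^0$ instead, by Lemma~\ref{L.ordinary}. Finally we extend $\cV^\delta$. Since $A\in\cV^\delta$, (I1) and (I2) hold.

\subsection{Window stages}\label{S.window}
Let $\delta$ be a window stage. Again we work in $V_\delta$, and write $\cV$ for $\cV^\delta$. Regard the iterand as adding a Cohen real $x\in(0,1)$, a Cohen sequence $y\in\Q^\omega$ (with $\Q$ discrete), and $\omega_1$ further Cohen reals. Fix names for the $\cW_k^{\delta+1}$ as at an ordinary stage.

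A \emph{window} is a sequence $W=(W(k))_k$ of open squares in the space of lines. We construct windows $W_\alpha$, with radii $r_\alpha$, and numbers $\varepsilon_\alpha\in\R_\cV$, such that for $\alpha<\beta<\omega_1$ we have modulo $\cV$
\[
W_\beta\subseteq W_\alpha\qquad\text{and}\qquad\varepsilon_\alpha\le\varepsilon_\beta\ll r_\beta.
\]
Let $\varepsilon_0=\tau$, and let $W_0$ have center $0$ and radius $\sqrt\tau$. At limit steps use saturation. Let $\cH$ be the filter generated by $\cV$ and the sets
\[
T_\alpha=\{k:y(k)=l(x)\text{ for some }l\in W_\alpha(k)\}.
\]
It is proper by the genericity of $y$. Each successor step has two parts, and by CH we can arrange that every task for either part is considered cofinally often.

\subsubsection*{First part}
The task is a pair of names, for $X\subseteq\omega$ and for $z$ as in case (V). These names, and names for the families $\cZ(z_k)$, depend on countably many Cohen reals. Include $x$ and $y$ among them, and view them all as the generic point of a Polish space $\Omega=\Omega_0\times(0,1)$. Conditions are basic open subsets of $\Omega$. Let $(a(k),b(k))$ be the center of $W_\alpha(k)$, and define a continuous function on $\Omega$ by
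\[
w_k=\frac{y(k)-a(k)-b(k)x}{r_\alpha(k)}.
\]
Rescale lines in the same way, so that $W_\alpha$ becomes $(-1,1)^2$. A \emph{box} is the product of a condition and a rational open interval. Enumerate the boxes.

For each of the first $k$ boxes choose, if possible, a condition $q$ forcing $k\in X$ such that the graph of $w_k\restriction q$ lies in the box. We take $q$ and $w_k[q]$ of diameter less than $1/k$. Let $Q_k$ be the finite set of chosen conditions. For $q\in Q_k$, Lemma~\ref{L.ultra}(3) gives $q^*\subseteq q$ and a finite set $Z_k(q)$ of old vectors such that
\begin{enumerate}
\item[(a)] $q^*$ forces that $z_k$ is in the $\cO$-span of $Z_k(q)$, and
\item[(b)] $b\cdot Z_k(q)\subseteq\cO$ whenever $b$ is old and $q$ forces $b\cdot z_k\in\cO$.
\end{enumerate}
For open $U\subseteq\Omega\times\R$ let $Q_k(U)$ consist of those $q\in Q_k$ for which the graph of $w_k\restriction q$ lies in $U$. Let $Q$ and $Q(U)$ be the ultraproducts by $\cV$.

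Apply Lemma~\ref{L.thin} to the algebra of internal subsets of $Q$, with $a=Q$, the poset of boxes, and the map $U\mapsto Q(U)$. The pairs consist of the sets $c_b^+=\{q:b\cdot Z(q)\subseteq\cO\}$, for $b\in K_\delta^d$, and their complements. By \eqref{E.breadth} we can take $m=d+1$. We obtain an internal $Q'\subseteq Q$. Put $Q'(U)=Q'\cap Q(U)$ and
\[
|b|_U=\max\{|b\cdot\zeta|:\zeta\in Z(q),\ q\in Q'(U)\}\qquad(b\in K_\delta^d).
\]
Here $|\cdot|$ is the valuation of $K_\delta$, and $\max\emptyset=0$. By \eqref{E.breadth} in each coordinate, $d$ of the vectors $\zeta$ suffice to compute this seminorm.

We check (S). Every $U$ includes a box $U_0$ that is either full or \emph{empty}, meaning $Q(U_0)=\emptyset$. An empty box can serve as $U'$. Suppose $U_0$ is full, and let $D$ be the $\cO$-module of all $b$ with $|b|\le1$ densely on $U$. If $b\in D$, then $c_b^+$ meets $Q'(U')$ for every $U'\in F(U_0)$, and so it includes one of these sets. Thus $D$ is covered by the finitely many modules $\{b:|b|_{U'}\le1\}$. A vector space over $\Q$ is not a finite union of proper subspaces, so one of them includes $D$. By homogeneity this $U'$ works for every $e$.

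By Lemma~\ref{L.strips} and the Baire category theorem there is a line $l\in(-1,1)^2$ with the following property. For every condition $J$ there are a condition $J'\subseteq J$ and an open $\cL_J\ni l$ such that $J'*\cL_J$ lies in a single full or empty box, and for all $\cN\subseteq\cL_J$
\begin{enumerate}
\item[(c)] $|b|_{J'*\cL_J}\le|b|_{J*\cN}$ for all $b\in K_\delta^d$, and
\item[(d)] if the box is full, then $Q'(J''*\cN)\ne\emptyset$ for each condition $J''\subseteq J'$.
\end{enumerate}
These statements also make sense when $\cN$ is a window. For fixed $J$ and $J''$ they are internal, because $K_\delta$ is an ultraproduct of valued fields. They hold for all windows $\cN\subseteq\cL_J$ of noninfinitesimal radius, since such a window includes a standard square. By overspill and saturation there is an infinitesimal $\kappa\ge\varepsilon_\alpha/r_\alpha$ such that they hold for all $J$ and all windows $\cN\subseteq\cL_J$ of radius at least $\kappa$.

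Let $\varepsilon_{\alpha+1}=\kappa r_\alpha$. Let $W'$ be the window that after rescaling has center $l$ and radius $\sqrt\kappa$. We shall have $W_{\alpha+1}\subseteq W'$. Hence (c) and (d) apply to the rescaled copy $\cN_\beta$ of $W_\beta$, for every $\beta>\alpha$.

\subsubsection*{Second part}
Let $r'$ be the radius of $W'$, and choose $\varepsilon_{\alpha+1}\ll r_{\alpha+1}\ll t_\alpha\ll r'$. Let $l^0$ be the center of $W'$ and $l^1=l^0+r'/2$. For some $e<2$ we shall let $W_{\alpha+1}$ have center $l^e$ and radius $r_{\alpha+1}$, and put $u_\alpha=l^e(x)$. Then $(u_\alpha,t_\alpha)_{\alpha<\omega_1}$ is a nest with limit $y$ modulo every ultrafilter extending $\cH$.

For $\gamma<\alpha$ we have $l^e(x)-u_\gamma=a+bx$ with old $a,b\ll t_\gamma$. For a local norm, $\rho(a+bx;t_\gamma,t_\alpha)$ is a continuous function of the real number $x$. A correct guess gives its values at rational $x$, and so determines it. This accounts for the last sentence of (I5).

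Extend the guessed values from the rationals by taking the lower limit. Let $R^e$ be the Borel set of all $(x,\sigma)\in(0,1)\times\alpha^\omega$ such that $\sigma$ traps $(l^e(x),t_\alpha)$ according to these values. If the guess is correct, $R^0$ and $R^1$ are disjoint by Lemma~\ref{L.trap}(1). The task is a condition and a name $\dot\sigma$ for an element of $\alpha^\omega$. If the two sets are disjoint, choose $e$ such that an extension of the condition forces $(x,\dot\sigma)\notin R^e$. Otherwise let $e=0$. This secures (I5), provided $\cV^{\delta+1}$ extends $\cH$.

\begin{lemma}\label{L.window}
The filter $\cH$ satisfies \textup{(L)} in $V_{\delta+1}$.
\end{lemma}

\begin{proof}
Let $X$ be positive, and suppose names for $X$ and $z$ were considered at step $\alpha$. Let $p\in\Omega$ be the generic point, and put
\[
X'=\{k:p\in q^*\text{ for some }q\in Q_k'\}\subseteq X.
\]
Since $T_{\alpha+1}\in\cH$, the numbers $w_k(p)$ converge to $l(x)$ along $\cH$. By genericity, every condition containing $p$ includes some $J$ with $p\in J'$.

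Consider any $J$ with $p\in J'$. The box around $J'*\cL_J$ contains $(p,w_k(p))$ for a positive set of $k\in X$. So it is not empty, and it is full. Let $J''\subseteq J'$, $\beta>\alpha$ and $Y\in\cV$. By (d) there are $k\in Y$ and $q\in Q_k'(J''*\cN_\beta(k))$. Then $q^*\subseteq J''$ forces $k\in X'\cap T_\beta$. Hence $X'$ is positive.

For such $J$ let $E_k^J$ consist of the old vectors $b$ with $b\cdot Z_k(q)\subseteq\cO$ for all $q\in Q_k'(J'*\cL_J)$. The strip $J'*\cL_J$ is a neighborhood of $(p,l(x))$, and the members of $Q_k$ have small graphs. So for all $k\in X'$ in some member of $\cH$, the witnessing $q$ belongs to $Q_k'(J'*\cL_J)$. By (a), $X'\subseteq_\cH X_{E^J}$.

Finally suppose $X\cap T_\beta\cap Y\subseteq X_b$, with $\beta>\alpha$ and $Y\in\cV$. For some $J$ with $p\in J'$, the condition $J$ forces $b_k\cdot z_k\in\cO$ for all $k\in X\cap T_\beta\cap Y$. For $k\in Y$, each $q\in Q_k'(J*\cN_\beta(k))$ forces $k\in X\cap T_\beta$. By (b), $|b|_{J*\cN_\beta}\le1$. By (c), $|b|_{J'*\cL_J}\le1$, that is, $b\in E^J$.
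\end{proof}

Lemma~\ref{L.extend} with $N=V_\delta[x,y]$, followed by Lemma~\ref{L.resolve}, gives $\cV^{\delta+1}\supseteq\cH$ satisfying (I1) and (I2). The construction is complete.

\section{Proofs}\label{S.proofs}

We work in $V_{\omega_2}$, where $2^{\aleph_0}=\aleph_2$. Let $\cV=\bigcup_\xi\cV^\xi$.

\subsection*{Proof of Theorem~\ref{T}(1)}
For $\cf\lambda=\omega$ let $K_\lambda$ be the union of the earlier fields. By (I1) we have a continuous chain of real closed valued fields of cardinality $\aleph_1$. Each is tame over its predecessor. After $\lambda$ of cofinality $\omega$, this follows from (I2) by taking the union of the families $\cZ(z)$ along a cofinal $\omega$-sequence. So the union $K$ of the chain satisfies the assumptions of Proposition~\ref{P.embed}, with $\kk=\R_\cV$.

The quotient map $\R^{\omega\times\omega}\to K$ induces a homomorphism from $c_0(\omega\times\omega)$ into the normed algebra $\fm+i\fm$, and hence into its completion. It vanishes on the dense ideal of finitely supported functions. It does not vanish on $(k,n)\mapsto2^{-k-n}$. Therefore it is discontinuous. \qed

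\subsection*{Proof of Theorem~\ref{T}(2)}
Assume otherwise. By Lemma~\ref{L.local} there is a local norm at an ultrafilter $\cY$ such that either $\cY=\cV$ or $\cV$ is not an image of $\cY$.

The iteration is ccc and its proper initial segments have cardinality at most $\aleph_1$. By the usual closure argument there is a club of $\delta$ such that, if $\cf\delta=\omega_1$, the restrictions of $\cY$, $\tau$, $\|\cdot\|$ and $\rho$ to $V_\delta$ are given by the restrictions of their names to $\bbP_\delta$. We may also assume that each inequality $f(\cY)\ne\cV$ with $f\in V_\delta$ has a witness in $V_\delta$. By $\diamondsuit$, the guess is correct at one such $\delta$, and this is a window stage or a tower stage.

Consider the nest provided by (I5). By Lemma~\ref{L.trap}(3) some $\sigma$ traps all of its terms. Fix $\gamma<\omega_1$ with $\sigma\in\gamma^\omega$. For each $\beta$ and $C$, the sequences that trap $(u_\beta,t_\beta)$ with constant $C$ form a closed set $R_{\beta,C}\subseteq\gamma^\omega$. The family of codes of these sets belongs to $V_{\delta+1}$.

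By (I4), $\sigma$ lies in an extension of $V_{\delta+1}$ by a countable poset. So there are a single $C$ and a single condition which forces $\sigma\in R_{\beta,C}$ for uncountably many $\beta$. Take in $V_{\delta+1}$ a branch through the tree of possible initial segments of $\sigma$ below this condition. It belongs to all of these closed sets. By Lemma~\ref{L.trap}(2) it traps every term of the nest, contradicting (I5). \qed

\section{Concluding remarks}

In our model the first implication in \eqref{E.imp} cannot be reversed for $X=[0,1]$, and the second cannot be reversed for $X=\beta\omega$. We have not determined what happens for spaces that lie between these extremes.

\begin{question}
Assume $D(c_0)$ holds and $D(\ell_\infty)$ fails. Is there a topological description of the compact spaces $X$ for which $D(C(X))$ holds?
\end{question}

The value $2^{\aleph_0}=\aleph_2$ was used in Proposition~\ref{P.embed}, where each field in the chain is exhausted by $\omega_1$ countable subfields. It was also used in every construction of \S\ref{S.iteration} that relies on CH in the intermediate models.

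\begin{question}
Is the conclusion of Theorem~\ref{T} consistent with $2^{\aleph_0}>\aleph_2$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ao}
Y.~Aoki, \emph{Discontinuous homomorphisms on $C(X)$ and the forcing axioms for EPC}, Ph.D. thesis, Shizuoka University, 2023.

\bibitem{BC}
W.~G. Bade and P.~C. Curtis, \emph{Homomorphisms of commutative Banach algebras}, Amer. J. Math. \textbf{82} (1960), 589--608.

\bibitem{BJZ}
B.~Balcar, T.~Jech, and J.~Zapletal, \emph{Semi-Cohen Boolean algebras}, Ann. Pure Appl. Logic \textbf{87} (1997), 187--208.

\bibitem{Bl}
A.~Blass, \emph{Near coherence of filters, I: Cofinal equivalence of models of arithmetic}, Notre Dame J. Formal Logic \textbf{27} (1986), 579--591.

\bibitem{Cu}
J.~Cuntz, \emph{On the continuity of semi-norms on operator algebras}, Math. Ann. \textbf{220} (1976), 171--183.

\bibitem{Da:Disc}
H.~G. Dales, \emph{A discontinuous homomorphism from $C(X)$}, Amer. J. Math. \textbf{101} (1979), 647--734.

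\bibitem{Da:Book}
H.~G. Dales, \emph{Banach algebras and automatic continuity}, Oxford University Press, 2000.

\bibitem{DW:Ind}
H.~G. Dales and W.~H. Woodin, \emph{An introduction to independence for analysts}, London Math. Soc. Lecture Note Series, vol. 115, Cambridge University Press, 1987.

\bibitem{DW:Super}
H.~G. Dales and W.~H. Woodin, \emph{Super-real fields}, Oxford University Press, 1996.

\bibitem{Du}
B.~A. Dumas, \emph{Discontinuous homomorphisms of $C(X)$ with $2^{\aleph_0}>\aleph_2$}, J. Symb. Log. \textbf{89} (2024), 665--696.

\bibitem{Es}
J.~Esterle, \emph{Injection de semi-groupes divisibles dans des alg\`ebres de convolution et construction d'homomorphismes discontinus de $C(K)$}, Proc. London Math. Soc. (3) \textbf{36} (1978), 59--85.

\bibitem{Ja}
A.~J\'arai, \emph{Regularity properties of functional equations in several variables}, Springer, 2005.

\bibitem{Jo}
B.~E. Johnson, \emph{Norming $C(\Omega)$ and related algebras}, Trans. Amer. Math. Soc. \textbf{220} (1976), 37--58.

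\bibitem{Kap:Max}
I.~Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. \textbf{9} (1942), 303--321.

\bibitem{Kap:Normed}
I.~Kaplansky, \emph{Normed algebras}, Duke Math. J. \textbf{16} (1949), 399--418.

\bibitem{Ke}
H.~J. Keisler, \emph{Measures and forking}, Ann. Pure Appl. Logic \textbf{34} (1987), 119--169.

\bibitem{Sh}
S.~Shelah, \emph{Proper forcing}, Lecture Notes in Mathematics, vol. 940, Springer, 1982.

\bibitem{Si}
A.~M. Sinclair, \emph{Homomorphisms from C*-algebras}, Proc. London Math. Soc. (3) \textbf{29} (1974), 435--452.

\bibitem{Wo}
W.~H. Woodin, \emph{A discontinuous homomorphism from $C(X)$ without CH}, J. London Math. Soc. (2) \textbf{48} (1993), 299--315.

\end{thebibliography}

\end{document}
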